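\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage[british]{babel}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\res}{\upharpoonright}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\U}{\mathcal{U}}

\begin{document}

\title{Uniformity almost everywhere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
We show that every measurable degree-invariant construction can be made uniform almost everywhere. In fact, a Lebesgue measurable Turing invariant function either has constant degree almost everywhere, or almost everywhere joins its argument with a fixed continuous degree. This proves the analogue of Steel's conjecture for Lebesgue measure. Along the way we find a treeable countable Borel equivalence relation which is not Borel reducible to Turing equivalence. This refutes Kechris's conjecture that Turing equivalence is universal. Finally, we determine the degree-invariant c.e.\ operators up to a null set, and we draw a consequence for Turing invariant functions on a cone.
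\end{abstract}

\maketitle

\section{Introduction}

Many arguments in computability theory provide a reduction for every oracle without providing one reduction that works for all of them. Building on work of Higuchi and Kihara \cite{higuchi-kihara}, Kuyper \cite{kuyper} proposed to measure this gap by the complexity of the choice involved: a reduction is \emph{$n$-uniform} if a suitable Turing functional can be selected by $\Pi^0_n$-conditions on the oracle. He showed that these levels form a proper hierarchy, even for reductions which use a random oracle.

Some of the oldest questions about this gap concern degree-invariant constructions. A function $f\colon 2^\omega \to 2^\omega$ is \emph{Turing invariant} if $x \equiv_T y$ implies $f(x) \equiv_T f(y)$. It is \emph{uniformly invariant} if indices for the second equivalence can be chosen depending only on indices for the first. Sacks \cite{sacks} asked whether Post's problem has a Turing invariant solution, and Lachlan \cite{lachlan} showed that it has no uniformly invariant one. Martin conjectured that, on a cone, the only definable Turing invariant functions are the constants and the transfinite iterates of the jump. Steel \cite{steel} and Slaman and Steel \cite{slaman-steel} proved this for uniformly invariant functions. Steel conjectured that non-uniformity never helps: every definable Turing invariant function should be equivalent, on a cone, to a uniformly invariant one.

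Kechris made a conjecture in the opposite direction, namely that Turing equivalence is a \emph{universal} countable Borel equivalence relation; see Dougherty and Kechris \cite{dougherty-kechris}. This would require a large supply of non-uniform invariant functions. It contradicts Martin's conjecture, and its uniform version is false by a result of Montalb\'an, Reimann and Slaman (see \cite{marks}). On the other hand, arithmetic equivalence is universal, by a theorem of Slaman and Steel (see the survey \cite{mss}).

Without uniformity, progress has mostly needed some other assumption on the function. There are results for regressive functions \cite{slaman-steel}, for order-preserving functions \cite{slaman-steel,lutz-siskind}, and for functions between the identity and the jump \cite{downey-shore}. Very recently it was shown that the Turing degrees have no non-trivial automorphism \cite{openai}.

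In this paper we replace `on a cone' by `almost everywhere', and we assume only that the function is measurable. In this setting we obtain a complete classification (Theorem \ref{thm-main}): \emph{either the degree of $f(x)$ is almost everywhere constant, or there is a point $p$ of the Hilbert cube such that $f(x)$ is almost everywhere equivalent to the join of $x$ and $p$.} The point $p$ is unique up to its continuous degree, in the sense of Miller \cite{miller}, and all continuous degrees occur. In particular, for invariant constructions all levels of uniformity collapse almost everywhere. We state this precisely in section \ref{sec-invariant}.

The proof starts from the observation that a non-uniform reduction becomes uniform once we discard a set of small measure. Arguments about uniformly invariant functions compose reductions arbitrarily often (see e.g.\ Bard \cite{bard}), so these small errors would ordinarily accumulate. We prevent this by taking majority votes along an expander, which we construct in section \ref{sec-expanders}. In section \ref{sec-recover} we use it to show that a countable-to-one invariant function computes its argument almost everywhere. In section \ref{sec-above} we classify the invariant functions which compute their argument. Two of our tools come from fault-tolerant distributed computing \cite{dlpsw,upfal}.

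Next, in section \ref{sec-universal} we refute Kechris's conjecture. We show that there is even a treeable equivalence relation which does not reduce to Turing equivalence on any set of positive measure. In section \ref{sec-classification} we remove the assumption that the function is countable-to-one, and so finish the classification.

Finally, in section \ref{sec-cone} we return to the questions of Sacks and Martin. We show that a degree-invariant c.e.\ operator almost everywhere just joins its oracle with a fixed c.e.\ set. We also show that, on a cone, a Borel Turing invariant function either ignores an added random oracle or commutes with adding it. We do not settle Sacks's question, or the conjectures of Martin and Steel, in their original form.

We write $\lambda$ for Lebesgue measure on $2^\omega$, and `almost every' always refers to $\lambda$. We identify $2^\omega \times 2^\omega$ with $2^\omega$ using the join $\oplus$. The Turing functional with index $e$ is $\Phi_e$, and we also regard functionals as monotone computable maps on finite strings. A measurable function agrees almost everywhere with a Borel function, so we take our functions to be Borel whenever this is convenient. We often use the following theorem of Sacks: if $z \leq_T b \oplus x$ for a non-null set of $x$, then $z \leq_T b$. For this and other background in computability theory we refer to Downey and Hirschfeldt \cite{downey-hirschfeldt}, and for descriptive set theory to Kechris \cite{kechris}.

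\section{Uniformly invariant functions}\label{sec-invariant}

In this section we introduce the functions that appear in the classification. Let us first see how Kuyper's levels apply to invariance. We say that $x \equiv_T y$ \emph{via} $e = \langle e_0,e_1 \rangle$ if $y = \Phi_{e_0}(x)$ and $x = \Phi_{e_1}(y)$.

\begin{defi}
Let $f\colon 2^\omega \to 2^\omega$ and $C \subseteq 2^\omega$. We say that $f$ is \emph{$n$-uniformly invariant on $C$} if there are uniformly $\Pi^0_n$-classes $\V_{e,i}$ and a computable array of indices $k_{e,i}$ with the following property. Whenever $x,y \in C$ and $x \equiv_T y$ via $e$, we have $x \in \bigcup_i \V_{e,i}$, and $f(y) = \Phi_{k_{e,i}}(f(x))$ for every $i$ with $x \in \V_{e,i}$. We say that $f$ is \emph{uniformly invariant on $C$} if there are indices $k_e$ which work without any case distinction.
\end{defi}

Every arithmetical Turing invariant function is $n$-uniformly invariant for some $n$: as in \cite[section 4]{kuyper}, let $\V_{e,i}$ say that the index $i$ works. A measurable function need not be on any of these levels. We will only need the following weak form of invariance.

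\begin{defi}
Let $S$ be a family of computable, measure-preserving homeomorphisms of $2^\omega$. We call $f$ \emph{$S$-invariant} if for every $s \in S$ we have $f(sx) \equiv_T f(x)$ for almost every $x$. We call $f$ \emph{almost invariant} if this holds for the family of all such homeomorphisms.
\end{defi}

Since $sx \equiv_T x$ for each such $s$, every function which is Turing invariant on a conull set is almost invariant.

A \emph{name} of a point $p \in [0,1]^\omega$ is a function $q\colon \omega^2 \to \mathbb{Q}$ such that $|q(i,k) - p_i| \leq 2^{-k}$ for all $i,k$. Write $p \leq p'$ if every name of $p'$ computes a name of $p$. The resulting degrees are the \emph{continuous degrees} of Miller \cite{miller}. The degree of $p$ is \emph{total} if $p$ has a name of least Turing degree. The total degrees form a copy of the Turing degrees, and Miller showed that there are non-total degrees.

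Andrews, Igusa, Miller and Soskova \cite{aims} observed that the join of a continuous degree with almost any set is total. The next definition makes this join explicit. We write $0.x$ for the real number with binary expansion $x$.

\begin{defi}
Let $p \in [0,1]^\omega$. Let $X_p$ consist of those $x$ such that $p_i + 0.y$ is irrational for every $i$ and every $y \equiv_T x$. For $x \in X_p$, let $J_p(x)$ be the join of $x$ with the sequence of binary expansions of the numbers $(p_i + 0.x)/2$. For $x \notin X_p$, let $J_p(x) = x$.
\end{defi}

The set $X_p$ is Turing invariant and has countable complement. For $x \in X_p$, one fixed algorithm computes $x$ and a name of $p$ from $J_p(x)$. Another computes $J_p(x)$ from $x$ and any name of $p$. In particular, if $p$ has the degree of a set $C$, then $J_p(x) \equiv_T x \oplus C$ on $X_p$.

\begin{prop}\label{prop-join}
The function $J_p$ is Borel and Turing invariant, and it is uniformly invariant on $X_p$. We have $J_p(x) \leq_T J_{p'}(x)$ for almost every $x$ if and only if $p \leq p'$.
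\end{prop}
\begin{proof}
Everything except the `only if' follows from the two algorithms just mentioned. So, assume that $J_p(x) \leq_T J_{p'}(x)$ almost everywhere, and let $q$ be a name of $p'$. Then $x \oplus q$ computes a name of $p$ for almost every $x$. By the Lebesgue density theorem, a single functional does so on more than half of some cylinder. Given $i$ and $k$, use $q$ to search for a rational $c$ such that, on more than half of this cylinder, the output at $(i,k+2)$ is within $2^{-k-1}$ of $c$. Such a $c$ exists, and every such $c$ is within $2^{-k}$ of $p_i$.
\end{proof}

We can now state our main result. Its proof will be completed in section \ref{sec-classification}.

\begin{thm}\label{thm-main}
Let $f\colon 2^\omega \to 2^\omega$ be measurable and almost invariant. Then exactly one of the following holds.
\begin{enumerate}
\item There is a $c \in 2^\omega$ such that $f(x) \equiv_T c$ for almost every $x$.
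\item There is a $p \in [0,1]^\omega$ such that $f(x) \equiv_T J_p(x)$ for almost every $x$.
\end{enumerate}
\end{thm}

Together with Proposition \ref{prop-join} this gives Steel's conjecture for Lebesgue measure. It also shows what replaces the hierarchy of jumps in this setting.

\begin{cor}
Every measurable Turing invariant function is almost everywhere Turing equivalent to a Borel function which is uniformly invariant outside a countable set. Ordered by Turing reducibility almost everywhere, the classes of those functions whose degree is not almost everywhere constant form a copy of the continuous degrees.
\end{cor}

We end this section with the lemma that lets us trade non-uniformity for a small error.

\begin{lem}\label{lem-one}
Let $g,h\colon 2^\omega \to 2^\omega$ be measurable. Suppose that $g$ is injective on a conull set and that $h(x) \leq_T g(x)$ almost everywhere. Then for every $\epsilon > 0$ there is a Turing functional $\Psi$ such that $\Psi(g(x)) = h(x)$ outside a set of measure less than $\epsilon$.
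\end{lem}
\begin{proof}
Restrict to a conull Borel set on which $g$ and $h$ are Borel and both hypotheses hold everywhere. Let $e(x)$ be the least index with $\Phi_{e(x)}(g(x)) = h(x)$. By the Lusin--Souslin theorem, the sets $\{g(x) \mid e(x) = k\}$ are disjoint Borel sets. The image measure $g_*\lambda$ is regular, so we can choose compact subsets $K_0,\dots,K_m$ of the first $m+1$ of these sets with total $g_*\lambda$-measure greater than $1-\epsilon$. Enclose them in disjoint clopen sets, and let $\Psi$ run $\Phi_k$ on the clopen set containing $K_k$.
\end{proof}

\section{Expanders}\label{sec-expanders}

Let $S$ be a finite list of computable, measure-preserving homeomorphisms of $2^\omega$. We associate with it the operator
\[P\phi = \frac{1}{|S|}\sum_{s \in S} \phi \circ s\]
on $L^2(\lambda)$. For a measurable set $A$ we write $PA$ for $P1_A$. Thus, $PA(x)$ is the fraction of $s \in S$ with $sx \in A$.

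\begin{defi}
We call $S$ an \emph{expander} if $\|P\phi - \int \phi\, d\lambda\|_2 \leq 0.005\, \|\phi\|_2$ for every $\phi \in L^2(\lambda)$.
\end{defi}

We will use three properties of expanders. The third is a measurable version of a familiar way of pruning a faulty network; see Upfal \cite{upfal}.

\begin{lem}\label{lem-exp}
Let $S$ be an expander and let $A,B$ be measurable.
\begin{enumerate}
\item If $s^{-1}(A) = A$ up to a null set for every $s \in S$, then $A$ is null or conull.
\item If $\lambda(A) \leq \theta - 0.01$, then $\lambda\{PA \geq \theta\} \leq \lambda(A)/2$.
\item If $\lambda(B) \leq 0.005$, then there is a measurable set $G$ disjoint from $B$ such that $\lambda(G) \geq 0.99$ and $PG(x) > 0.98$ for every $x \in G$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), the function $1_A - \lambda(A)$ has integral $0$ and is fixed by $P$, so it vanishes. For (2), Chebyshev's inequality gives the bound $(0.005/0.01)^2\lambda(A)$.

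For (3), let $B_0 = B$ and $B_{k+1} = B \cup \{PB_k \geq 0.02\}$. This sequence is increasing. By (2) and induction, $\lambda(B_k) \leq 0.01$ for all $k$. Let $G$ be the complement of $\bigcup_k B_k$. If $PG(x) \leq 0.98$, then $PB_k(x) \geq 0.02$ for some $k$, because $S$ is finite. Hence $x \notin G$.
\end{proof}

We refer to (1) as \emph{ergodicity}, and we call a set $G$ as in (3) a \emph{core avoiding $B$}. Note that $B$ may be chosen after $S$. So, by Lemma \ref{lem-one}, we can find a core on which one fixed reduction for each $s \in S$ is correct.

We now construct an expander. Regard $2^\omega$ as the group of pairs $(u,v)$ of binary sequences under bitwise addition modulo $2$. Let $\sigma$ be the shift, given by $(\sigma u)(k) = u(k+1)$. Fix $d = 10^6$, and for $1 \leq i \leq d$ let
\[b_i(u,v) = (u + \sigma^i v, v), \qquad \iota(u,v) = (v,u), \qquad s_i = b_i \circ \iota \circ b_i.\]
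Explicitly,
\[s_i(u,v) = (v + \sigma^i u_i,\, u_i), \qquad\text{where } u_i = u + \sigma^i v.\]
Each $s_i$ is a computable involution. It is also an automorphism of the compact group, so it preserves $\lambda$. Let $S_0 = (s_1,\dots,s_d)$. The following proof is a ping-pong estimate of the kind introduced by Powers \cite{powers}.

\begin{prop}\label{prop-s0}
For $S_0$ we have $\|P\phi - \int \phi\,d\lambda\|_2 \leq 0.002\,\|\phi\|_2$, so $S_0$ is an expander. Furthermore, no non-empty word in $s_1,\dots,s_d$ without two equal adjacent letters acts as the identity.
\end{prop}
\begin{proof}
For polynomials $g = \sum g_k T^k$ and $h = \sum h_k T^k$ over the field with two elements, let
\[\chi_{g,h}(u,v) = (-1)^{\sum g_k u(k) + \sum h_k v(k)}.\]
The $\chi_{g,h}$ with $(g,h) \neq (0,0)$ form an orthonormal basis for the functions of integral $0$. We have
\[\chi_{g,h} \circ b_i = \chi_{g,h+T^i g} \qquad\text{and}\qquad \chi_{g,h} \circ \iota = \chi_{h,g}.\]
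Let $D$ be the set of basis elements with $\deg h \leq \deg g$, where $\deg 0 = -\infty$, and let $D_i = \{\chi \circ b_i \mid \chi \in D\}$. Every $\chi_{g,h} \in D_i$ satisfies $g \neq 0$ and $\deg h = \deg g + i$, so the $D_i$ are pairwise disjoint. Composition with $\iota$ sends every basis element outside $D$ into $D$. Therefore the unitary operator $U_i\phi = \phi \circ s_i$ sends every basis element outside $D_i$ into $D_i$.

Let $\Pi_i$ be the orthogonal projection onto the closed span of $D_i$. For unit vectors $\phi,\psi$ of integral $0$ we get
\[|\langle U_i\phi,\psi\rangle| \leq |\langle U_i\Pi_i\phi,\psi\rangle| + |\langle U_i(1-\Pi_i)\phi,\Pi_i\psi\rangle| \leq \|\Pi_i\phi\|_2 + \|\Pi_i\psi\|_2.\]
By Cauchy--Schwarz the sum over $i$ is at most $2\sqrt{d}$. Dividing by $d$ gives the first claim.

Given a word as in the second claim, choose $j$ different from the indices of its first and last letters, and take $\chi \in D_j$. Applying the corresponding operators $U_i$ in turn moves $\chi$ through the sets $D_i$. It ends outside $D_j$, so the word is not the identity.
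\end{proof}

The maps $s_i$ also push nearby points apart. For $x = (u,v)$, write $x[n]$ for $(u \res n, v \res n)$. Note that $(s_i x)[n]$ only depends on $x[n+2d]$. For a sequence or a pair of sequences, let $\ord$ denote the first position at which a $1$ occurs, with $\ord(0) = \infty$.

\begin{lem}\label{lem-apart}
If $\ord(w) = n$ with $2d \leq n < \infty$, then $\ord(s_i w) < n$ for all but at most one $i$.
\end{lem}
\begin{proof}
Let $w = (u,v)$. We have $\ord(\sigma^i v) = \ord(v) - i$, and this equals $\ord(u)$ for at most one $i$. For every other $i$, the number $\ord(u_i) = \min(\ord(u),\ord(v)-i)$ lies between $n-d$ and $n$. Hence
\[\ord(\sigma^i u_i) = \ord(u_i) - i < n \leq \ord(v),\]
and so $\ord(v + \sigma^i u_i) < n$.
\end{proof}

\section{Recovering the argument}\label{sec-recover}

Our first application shows that an invariant function cannot hide its argument if it is countable-to-one.

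\begin{thm}\label{thm-recover}
Let $f$ be measurable, $S_0$-invariant, and countable-to-one on a conull set. Then $x \leq_T f(x)$ for almost every $x$.
\end{thm}
\begin{proof}
By the Lusin--Novikov theorem, some conull set can be partitioned into Borel sets $C_0,C_1,\dots$ on each of which $f$ is injective. Prefixing $0^k1$ to $f(x)$ for $x \in C_k$ does not change its degree. So, we may assume that $f$ is injective on a conull set.

By Lemma \ref{lem-one} there are functionals $\Psi_0,\dots,\Psi_d$ such that, outside a set of measure at most $0.005$,
\[\Psi_0(f(x)) = x[2d] \qquad\text{and}\qquad \Psi_i(f(x)) = f(s_i x) \quad (1 \leq i \leq d).\]
Here we code the finite object $x[2d]$ by a computable sequence. Let $G$ be a core avoiding the exceptional set.

We define oracle procedures $R_n$, uniformly in $n \geq 2d$, such that
\[R_n(f(x)) = x[n] \qquad\text{for every } x \in G.\]
Let $R_{2d} = \Psi_0$. To compute $R_{n+1}(z)$, first compute $R_n(z)$. Then run the $d$ computations $R_n(\Psi_i(z))$ in parallel, until we find a pair $\xi$ of strings of length $n+2d$ such that $\xi[n] = R_n(z)$ and
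\[R_n(\Psi_i(z)){\downarrow} = (s_i\xi)[n] \qquad\text{for at least $0.9d$ values of } i.\]
Output $\xi[n+1]$.

Assume that $R_n$ is correct on $G$, and let $z = f(x)$ with $x \in G$. For more than $0.98d$ values of $i$ we have $s_i x \in G$, and hence $R_n(\Psi_i(z)) = (s_i x)[n]$. So $x[n+2d]$ is eventually an acceptable choice for $\xi$, and the search halts.

Whichever $\xi$ is found, it satisfies $(s_i\xi)[n] = (s_i x)[n]$ for at least $0.88d$ values of $i$. Pad $\xi$ with zeros and let $w = \xi + x$. Then $\ord(w) \geq n$, and $\ord(s_i w) \geq n$ for at least two values of $i$. By Lemma \ref{lem-apart} we have $\ord(w) > n$, that is, $\xi[n+1] = x[n+1]$.

Thus $x \leq_T f(x)$ for every $x \in G$. By ergodicity this holds almost everywhere.
\end{proof}

\begin{rem}
This gives another proof of the rigidity theorem of \cite{openai}. By Slaman and Woodin \cite{slaman-woodin}, every automorphism $\pi$ of the Turing degrees is induced by a Borel function, which is necessarily countable-to-one. Applying Theorem \ref{thm-recover} to $\pi$ and $\pi^{-1}$, we see that $\pi$ fixes almost every degree. For any $a$ it therefore fixes the degree of $x \oplus (x \mathbin{\triangle} a) \equiv_T a \oplus x$ for almost every $x$. By Sacks's theorem $\pi(\deg a) \leq \deg a$, and the same holds for $\pi^{-1}$.
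\end{rem}

\section{Functions above the identity}\label{sec-above}

In this section we classify the invariant functions which compute their argument. Throughout the next three lemmas, $S$ is an expander and $f$ is a measurable $S$-invariant function of the form $f(x) = x \oplus f_1(x)$. In particular, $f$ is injective.

\begin{defi}
A \emph{table of length $n$} is a continuous function $h\colon 2^\omega \to 2^n$, which we regard as a finite object. Its \emph{error} is
\[\err(h) = \lambda\{x \mid h(x) \neq f(x) \res n\}.\]
A \emph{sketch} of $f$ is a sequence $(h_n)_{n \in \omega}$ such that $h_n$ is a table of length $n$ with $\err(h_n) \leq 0.1$.
\end{defi}

We first show that a single value of $f$ contains a sketch of the whole function.

\begin{lem}\label{lem-sample}
For almost every $x$, the set $f(x)$ computes a sketch of $f$.
\end{lem}
\begin{proof}
Using Lemmas \ref{lem-one} and \ref{lem-exp}, fix functionals $\Psi_s$ and a core $G$ such that $\Psi_s(f(x)) = f(sx)$ for all $x \in G$ and $s \in S$.

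For a table $h$ of length $n$ we define $\Sigma^0_1$-classes $\U_{h,k}$, uniformly in $h$ and $k$. Let
\[\U_{h,0} = \{x \oplus w \mid h(x) = (x \oplus w) \res n\}.\]
Put $z$ into $\U_{h,k+1}$ once, for a fraction at least $0.95$ of the $s \in S$, the output of $\Psi_s(z)$ extends a string enumerated into $\U_{h,k}$.

Let $A_k = \{x \in G \mid f(x) \in \U_{h,k}\}$ and $A'_k = G \setminus A_k$. Since $G$ is a core,
\[A_{k+1} \subseteq \{PA_k \geq 0.93\} \qquad\text{and}\qquad A'_{k+1} \subseteq \{PA'_k \geq 0.03\}.\]
Also, $\lambda(A_0) \leq 1 - \err(h)$ and $\lambda(A'_0) \leq \err(h)$. So Lemma \ref{lem-exp}(2) gives, for all $k$:
\begin{itemize}
\item if $\err(h) > 0.1$, then $\lambda(A_k) \leq 2^{-k}$;
\item if $\err(h) \leq 0.02$, then $\lambda(A'_k) \leq 2^{-k}$.
\end{itemize}

Let $h^0,h^1,\dots$ be a computable list in which every table appears infinitely often. Say that $x$ \emph{accepts} $k$ if $f(x) \in \U_{h^k,k}$. By the Borel--Cantelli lemma, for almost every $x \in G$ there is a $k_0$ such that, for $k \geq k_0$, the point $x$ accepts $k$ if $\err(h^k) \leq 0.02$ and does not accept $k$ if $\err(h^k) > 0.1$.

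Since $f$ is measurable, there are tables of every length with error at most $0.02$. So $f(x)$ computes a sketch: given $n$, search for an accepted $k \geq k_0$ such that $h^k$ has length $n$. By ergodicity, the conclusion extends from almost every $x \in G$ to almost every $x$.
\end{proof}

The tables in a sketch may be wrong on different sets, so that almost every $x$ gets a wrong answer infinitely often. Nevertheless, the errors can be corrected.

\begin{lem}\label{lem-correct}
If $\bar h = (h_n)_{n \in \omega}$ is a sketch of $f$, then $f(x) \leq_T x \oplus \bar h$ for almost every $x$.
\end{lem}
\begin{proof}
This time, fix functionals $\Theta_s$ and a core $G$ such that $\Theta_s(f(sx)) = f(x)$ for all $x \in G$ and $s \in S$. We define continuous functions $h_{n,k}\colon 2^\omega \to 2^{<\omega}$. Let $h_{n,0} = h_n$. Let $h_{n,k+1}(x)$ be the longest string which is an initial segment of $\Theta_s(h_{n,k}(sx))$ for more than half of the $s \in S$. These functions are finite objects, computable from $\bar h$ uniformly in $n$ and $k$.

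To analyse them, let
\[E_{n,0} = \{x \in G \mid h_n(x) \neq f(x) \res n\}, \qquad E_{n,k+1} = \{x \in G \mid PE_{n,k}(x) \geq 0.4\}.\]
By Lemma \ref{lem-exp}(2) we have $\lambda(E_{n,k}) \leq 2^{-k}$. We claim that for all $k$ and all $x \in G$:
\begin{enumerate}
\item[(a)] if $x \notin E_{n,k}$, then $h_{n,k}(x)$ is an initial segment of $f(x)$;
\item[(b)] for every $m$ there is an $N$ such that $|h_{n,k}(x)| \geq m$ whenever $n \geq N$ and $x \notin E_{n,k}$.
\end{enumerate}
Both are clear for $k=0$. Assume that they hold for $k$. If $x \in G \setminus E_{n,k+1}$, then $sx \in G \setminus E_{n,k}$ for a fraction more than $0.58$ of the $s$. For these $s$, the string $\Theta_s(h_{n,k}(sx))$ is an initial segment of $f(x)$. Every majority contains such an $s$, which proves (a) for $k+1$. For (b), choose $m'$ such that $|\Theta_s(f(sx) \res m')| \geq m$ for all $s$. Then take the maximum of the bounds $N$ for $k$ and $m'$ at the finitely many points $sx \in G$. This proves the claim.

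By (b) and dominated convergence, for all $k$ and $m$ we have
\begin{equation}\label{eq-long}
\limsup_{n \to \infty} \lambda\{x \in G \mid |h_{n,k}(x)| < m\} \leq 2^{-k}.
\end{equation}

We do not know $G$, so we cannot tell how large $n$ should be. Instead, we accept answers in batches which are large compared with their possible error. Given $m$, we define a partial function $g_m\colon 2^\omega \to 2^m$ as follows. Go through all pairs $(n,k)$ in a computable order. At step $(n,k)$, let $D$ be the clopen set of those $x$ for which $g_m(x)$ is not yet defined and $|h_{n,k}(x)| \geq m$. If $\lambda(D) \geq 2^{m-k}$, define $g_m(x) = h_{n,k}(x) \res m$ for all $x \in D$. Otherwise, do nothing. Then $g_m$ is partial $\bar h$-computable, uniformly in $m$.

By (a), the points of $G$ which get a wrong value in a batch $D$ have measure at most $2^{-k} \leq 2^{-m}\lambda(D)$. The batches are disjoint, so
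\begin{equation}\label{eq-wrong}
\lambda\{x \in G \mid g_m(x){\downarrow} \neq f(x) \res m\} \leq 2^{-m}.
\end{equation}

Next, assume towards a contradiction that $Z = \{x \in G \mid g_m(x){\uparrow}\}$ has positive measure. Choose $k$ with $2^{m-k} + 2^{1-k} \leq \lambda(Z)$. By \eqref{eq-long}, there is an $n$ such that $|h_{n,k}(x)| \geq m$ on a subset of $Z$ of measure at least $2^{m-k}$. Then step $(n,k)$ defines $g_m$ on this subset, which is impossible.

So, for almost every $x \in G$, all values $g_m(x)$ are defined. By \eqref{eq-wrong} and the Borel--Cantelli lemma, almost every such $x$ satisfies $g_m(x) = f(x) \res m$ for all large $m$. Hence $f(x) \leq_T x \oplus \bar h$, and ergodicity completes the proof.
\end{proof}

Different values $f(x)$ may compute different sketches. To extract a single point of the Hilbert cube from them, we let them run an approximate agreement protocol, adapted from Dolev, Lynch, Pinter, Stark and Weihl \cite{dlpsw}.

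\begin{lem}\label{lem-agree}
There is a $p \in [0,1]^\omega$ such that every name of $p$ computes a sketch of $f$, and such that $f(x)$ computes a name of $p$ for almost every $x$.
\end{lem}
\begin{proof}
By the previous two lemmas and Fubini's theorem, $f(y) \leq_T f(x) \oplus y$ for almost every pair $(x,y)$. Let $\epsilon = 0.005$. By Lemma \ref{lem-one} there is a functional $\Lambda$ such that $\Lambda(f(x) \oplus y) = f(y)$ outside a set of pairs of measure less than $\epsilon^2$. Let $H$ be the set of $x$ for which this equation fails on a set of $y$ of measure less than $\epsilon$. Then $\lambda(H) > 1-\epsilon$.

Call an oracle procedure $v$ with output in $\mathbb{Q} \cap [0,1]$ \emph{good} if $v(f(x))$ halts for every $x \in H$. Given $v$ and an oracle $z$, we define the \emph{poll of $v$ at $z$} as follows. Wait until $v(\Lambda(z \oplus y))$ has halted on a clopen set of $y$ of measure greater than $1-2\epsilon$. The poll is the rational step function $w$ which takes the resulting values on this clopen set, and is $0$ elsewhere.

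Suppose that $v$ is good and that $z = f(x)$ with $x \in H$. The set of $y \in H$ with $\Lambda(z \oplus y) = f(y)$ has measure greater than $1-2\epsilon$. So the poll is defined, and
\begin{equation}\label{eq-poll}
\lambda\{y \in H \mid w(y) = v(f(y))\} > 1 - 4\epsilon = 0.98.
\end{equation}

Fix a table $h$ of length $n$. We define good procedures $v_0,v_1,\dots$, uniformly in $h$. We write $I_k$ for the smallest closed interval containing $\{v_k(f(x)) \mid x \in H\}$.

Let $v_*(x \oplus x_1)$ be $1$ if $h(x) \neq (x \oplus x_1) \res n$, and $0$ otherwise. Let $v_0(z)$ be the integral of the poll of $v_*$ at $z$. By \eqref{eq-poll}, every point of $I_0$ is within $0.02$ of $\err(h)$.

To compute $v_{k+1}(z)$, take the poll $w$ of $v_k$ at $z$. Let $\alpha$ be least with $\lambda\{w \leq \alpha\} \geq 1/4$, and let $\beta$ be greatest with $\lambda\{w \geq \beta\} \geq 1/4$. Output $(\alpha+\beta)/2$.

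Write $I_k = [a,b]$, and let $m \in I_k$ be a median of $v_k \circ f$ on $H$. Suppose that $z = f(x)$ with $x \in H$. By \eqref{eq-poll}, the set $\{w \leq \alpha\}$ contains some $y \in H$ with $w(y) = v_k(f(y))$, so $a \leq \alpha$. Also, $\lambda\{w \leq m\} \geq \lambda(H)/2 - 0.02 > 1/4$, so $\alpha \leq m$. Symmetrically, $m \leq \beta \leq b$. Since $m$ does not depend on $x$, we conclude that
\[I_{k+1} \subseteq \left[\frac{a+m}{2},\frac{m+b}{2}\right].\]

Thus the intervals $I_k$ are nested, and $I_k$ has length at most $2^{-k}$. Let $p_h$ be their common point, and let $p$ be the sequence of all $p_h$, in a computable enumeration of the tables. For $x \in H$, the numbers $v_k(f(x))$ form an $f(x)$-computable name of $p$. By ergodicity, $f(x)$ computes a name of $p$ for almost every $x$.

Finally, $|p_h - \err(h)| \leq 0.02$ for every $h$. So there are tables of every length with $p_h < 0.05$, and each of them has error less than $0.1$. Any name of $p$ can search for these tables.
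\end{proof}

\begin{thm}\label{thm-above}
Let $S$ be an expander, and let $f$ be measurable and $S$-invariant with $x \leq_T f(x)$ almost everywhere. Then there is a $p \in [0,1]^\omega$ such that $f(x) \equiv_T J_p(x)$ for almost every $x$.
\end{thm}
\begin{proof}
We may replace $f(x)$ by $x \oplus f(x)$. Let $p$ be as in Lemma \ref{lem-agree}. Then $J_p(x) \leq_T f(x)$ almost everywhere.

Conversely, $J_p(y)$ computes a sketch of $f$ for every $y \in X_p$. By Lemma \ref{lem-correct} and Fubini's theorem, for almost every $x$ we have
\[f(x) \leq_T x \oplus J_p(y) \leq_T J_p(x) \oplus y \qquad\text{for almost every } y.\]
By Sacks's theorem, $f(x) \leq_T J_p(x)$.
\end{proof}

\section{Turing equivalence is not universal}\label{sec-universal}

A Borel equivalence relation is \emph{countable} if all its classes are countable. It is \emph{treeable} if its classes are the connected components of an acyclic Borel graph. A \emph{reduction} of $E$ to $F$ is a function $f$ such that $x \mathrel{E} y$ if and only if $f(x) \mathrel{F} f(y)$. A countable Borel equivalence relation is \emph{universal} if every countable Borel equivalence relation has a Borel reduction to it.

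The results so far only use invariance under the finitely many maps in $S_0$. Their conclusion, however, is a function which respects all of Turing equivalence. Such a function identifies too much to be a reduction.

\begin{thm}\label{thm-tree}
There is a treeable countable Borel equivalence relation $E$ on a conull Borel subset of $2^\omega$ such that no restriction of $E$ to a set of positive measure has a measurable reduction to $\equiv_T$.
\end{thm}
\begin{proof}
Let $\Gamma$ be the group generated by $S_0$. By Proposition \ref{prop-s0} it is the free product of $d$ groups of order two.

For $\gamma \neq 1$, the homomorphism $x \mapsto \gamma x + x$ is given by a non-zero $2 \times 2$ matrix of polynomials in $\sigma$. Every non-zero polynomial in $\sigma$ is surjective, since we can solve for a preimage one bit at a time. So this homomorphism has infinite range. Its non-empty fibres all have the same measure, and therefore
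\begin{equation}\label{eq-null}
\lambda\{x \mid \gamma x + x = c\} = 0 \qquad\text{for all $\gamma \neq 1$ and all } c.
\end{equation}
Taking $c=0$, we see that $\Gamma$ acts freely on a conull invariant Borel set. Let $E$ be the orbit equivalence relation on this set. The graph joining $x$ to each $s_i x$ shows that $E$ is treeable.

Assume towards a contradiction that $f$ is a measurable reduction of $E \res A$ to $\equiv_T$, where $\lambda(A) > 0$. By ergodicity, almost every orbit meets $A$. Extend $f$ to these orbits by letting $f(x) = f(\gamma x)$ for $x \notin A$, where $\gamma$ is first in a fixed enumeration of $\Gamma$ with $\gamma x \in A$. The result is a measurable reduction on a conull set. In particular, it is $S_0$-invariant and countable-to-one. By Theorems \ref{thm-recover} and \ref{thm-above}, there is a $p$ such that $f(x) \equiv_T J_p(x)$ almost everywhere.

Let $c \neq 0$ be computable. Then $x + c \equiv_T x$, so $f(x+c) \equiv_T f(x)$ for almost every $x$. Since $f$ is a reduction, $x + c$ lies in the orbit of $x$ for almost every $x$. This contradicts \eqref{eq-null}.
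\end{proof}

\begin{cor}
Turing equivalence is not a universal countable Borel equivalence relation.
\end{cor}

\section{The classification}\label{sec-classification}

To prove Theorem \ref{thm-main}, it remains to show that an almost invariant function of non-constant degree computes its argument. We will split the argument into two halves, and show that the function is countable-to-one in the first half when the second is fixed.

For this we need an expander which commutes with a large group of translations. In this section we identify $2^\omega$ with the group $\Z_2$ of $2$-adic integers, and $+$ denotes addition with carries. The Haar measure of this group is again $\lambda$. For $y = x \oplus w$ and $r \in \Z_2$, let
\[\tau_r(y) = x \oplus (w+r).\]
This defines a measure-preserving action of $\Z_2$.

\begin{lem}\label{lem-s1}
There is an expander $S_1$ whose members commute with every $\tau_r$.
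\end{lem}
\begin{proof}
Let $\hat s_i(x \oplus w) = s_i x \oplus w$ and $\zeta(x \oplus w) = x \oplus (w+x)$. These maps commute with every $\tau_r$. Let $S_1$ list the maps $\hat s_i \circ \zeta \circ \hat s_j$ for $1 \leq i,j \leq d$.

The operator associated with $S_1$ is $QZQ$, where $Q$ averages over the $\hat s_i$ and $Z\phi = \phi \circ \zeta$. Let $M$ be the operator which integrates out $x$. By Proposition \ref{prop-s0} we have $\|Q-M\| \leq 0.002$, and hence $\|QZQ - MZM\| \leq 0.004$. Now $M\phi$ is a function $\psi(w)$ of $w$ alone, so
\[MZM\phi = \int \psi(w+x)\,d\lambda(x) = \int \phi\,d\lambda.\qedhere\]
\end{proof}

\begin{lem}\label{lem-gap}
Let $g$ be measurable and almost invariant, and let
\[\Delta_g(r) = \lambda\{y \mid g(\tau_r y) \neq g(y)\}.\]
Then either $\{r \mid \Delta_g(r) \leq 0.4\}$ is finite, or for every $r$ we have $g(\tau_r y) \equiv_T g(y)$ for almost every $y$.
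\end{lem}
\begin{proof}
Write $\Delta$ for $\Delta_g$. We have $\Delta(-r) = \Delta(r)$ and $\Delta(r+r') \leq \Delta(r) + \Delta(r')$. Translation is continuous in measure, so $\lambda\{y \mid g(\tau_r y) \res n \neq g(y) \res n\}$ is continuous in $r$. Taking the supremum over $n$, we see that $\Delta$ is lower semicontinuous.

For almost every $y$, let $e(y) = (e_s(y))_{s \in S_1}$ list the least indices with
\[\Phi_{e_s(y)}(g(sy)) = g(y).\]
Then $e$ is measurable and has countable range. So there is an open subgroup $V$ of $\Z_2$ such that $\lambda\{y \mid e(\tau_r y) \neq e(y)\} \leq 0.1$ for all $r \in V$.

Fix $r \in V$ and let $N = \{y \mid g(\tau_r y) \neq g(y)\}$. Suppose that $e(\tau_r y) = e(y)$ and that $sy \notin N$ for some $s \in S_1$. Then $g(s\tau_r y) = g(\tau_r sy) = g(sy)$, and applying $\Phi_{e_s(y)}$ gives $g(\tau_r y) = g(y)$. So, up to a null set,
\[N \subseteq \{y \mid e(\tau_r y) \neq e(y)\} \cup \{PN = 1\},\]
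where $P$ is the operator associated with $S_1$. If $\Delta(r) \leq 0.8$, then Lemma \ref{lem-exp}(2) gives $\Delta(r) \leq 0.1 + \Delta(r)/2$, that is, $\Delta(r) \leq 0.2$. It follows that
\[K = \{r \in V \mid \Delta(r) \leq 0.8\}\]
is a closed subgroup of $\Z_2$.

If $K = \{0\}$, then each of the finitely many cosets of $V$ contains at most one $r$ with $\Delta(r) \leq 0.4$. This is the first alternative.

Otherwise $K$ contains $2^j\Z_2$ for some $j$. Let $L$ be the group of those $r$ for which $g(\tau_r y) \equiv_T g(y)$ almost everywhere. For $r \in K$, this equivalence holds on a set of positive measure which is invariant under $S_1$ up to null sets. So $K \subseteq L$ by ergodicity. We also have $1 \in L$, because $g$ is almost invariant. Hence $L \supseteq \Z + 2^j\Z_2 = \Z_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The two cases exclude each other, since $J_p(x) \geq_T x$. We may assume that $f$ is Borel. Write its argument as $t \oplus y$ with $y = x \oplus w$, and write $f(t,y)$ or $f(t,x,w)$ for its value. There are only countably many computable homeomorphisms. So, by Fubini's theorem, $f_t = f(t,\cdot)$ is almost invariant for almost every $t$, and $f(\cdot,y)$ is almost invariant for almost every $y$.

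Consider the set of quadruples $(t,x,w,w')$ with $f(t,x,w) \equiv_T f(t,x,w')$. Up to null sets it is invariant under changing any one bit, so it is null or conull by Kolmogorov's 0-1-law.

First, assume that it is conull. Permuting $t$, $x$ and $w$ preserves the degree of $f$ almost everywhere. Therefore
\[f(t,x,w) \equiv_T f(t,x,w') \equiv_T f(t,x',w') \equiv_T f(t',x',w')\]
for almost every choice of the six variables. By Fubini's theorem, case (1) holds.

\bigskip

From now on, assume that the set is null. Then the second alternative of Lemma \ref{lem-gap} fails for almost every $f_t$. So there is a conull set $T$ such that
\[F_t = \{r \mid \Delta_{f_t}(r) \leq 0.4\}\]
is finite for every $t \in T$. Define
\[g_t(y) = y \oplus \big(f(t,y) \oplus f(t,\tau_t y)\big).\]
The map $(t,y) \mapsto (t,\tau_t y)$ is a computable, measure-preserving homeomorphism. Hence $g_t(y) \equiv_T y \oplus f(t,y)$ for almost every $(t,y)$, and $g_t$ is almost invariant for almost every $t$. By Lemma \ref{lem-sample},
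\begin{equation}\label{eq-sketch}
y \oplus f(t,y) \text{ computes a sketch of } g_t
\end{equation}
for almost every $(t,y)$. Note that \eqref{eq-sketch} is a Borel condition on $(t,y)$.

We claim that a given sequence of tables is a sketch of $g_t$ for only finitely many $t \in T$. Indeed, suppose that it is a sketch of both $g_t$ and $g_{t'}$. For every $n$, the first $n$ bits of $g_t$ and $g_{t'}$ differ on a set of measure at most $0.2$. These sets increase with $n$, so $g_t = g_{t'}$ outside a set of measure at most $0.2$. Since $\tau_{t'}$ preserves $\lambda$, each of the two equations
\[f(t,\tau_t y) = f(t',\tau_{t'} y) \qquad\text{and}\qquad f(t',\tau_{t'} y) = f(t,\tau_{t'} y)\]
fails on a set of $y$ of measure at most $0.2$. Thus $t - t' \in F_t$, which proves the claim.

Now fix $y$ such that $f(\cdot,y)$ is almost invariant and \eqref{eq-sketch} holds for almost every $t$. For any $z$, the set $y \oplus z$ computes only countably many sequences of tables. By the claim, $f(\cdot,y)$ is therefore countable-to-one on a conull set. Theorem \ref{thm-recover} gives $t \leq_T f(t,y)$ for almost every $t$.

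So $t \leq_T f(t,y)$ for almost every pair $(t,y)$. Exchanging the two halves, we also get $y \leq_T f(y,t) \equiv_T f(t,y)$ almost everywhere. Thus $f$ computes its argument almost everywhere, and case (2) holds by Theorem \ref{thm-above}.
\end{proof}

\section{Post's problem and Martin's conjecture}\label{sec-cone}

Sacks's question asks for a c.e.\ operator $W$ such that $x \oplus W^x$ is Turing invariant and lies strictly between $x$ and $x'$ for every $x$. The next theorem shows that, for almost every oracle, an invariant operator can do no more than repeat a single unrelativised construction.

\begin{thm}
Let $W$ be a c.e.\ operator such that $f(x) = x \oplus W^x$ is almost invariant. Then there is a c.e.\ set $B$ such that $f(x) \equiv_T x \oplus B$ for almost every $x$.
\end{thm}
\begin{proof}
Let $p$ be as in Theorem \ref{thm-above}, and let $q$ be a name of $p$. Write $f_s(x) = x \oplus W^x_s$ for the approximation to $f(x)$ at stage $s$.

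Consider any $\{0,1\}$-valued functional $\Psi$ such that $\Psi(f(x))$ is total outside a set of measure $0.01$. Let $C_s(k)$ be the least $j$ such that $\Psi(f_s(x) \res s)(k){\downarrow} = j$ on a set of $x$ of measure greater than $0.4$, and let $C_s(k) = 0$ if there is no such $j$. This is a computable array. We claim that $q$ computes a function $m$ such that
\begin{equation}\label{eq-modulus}
\lambda\{x \mid \Psi(f(x))(k) = C_s(k)\} > 0.2 \qquad\text{for all } s \geq m(k).
\end{equation}

By Lemma \ref{lem-one}, fix $\Theta$ such that $\Theta(x \oplus q) = f(x)$ outside a set of measure $0.01$. Given $k$, search for $n \leq s_0$ and a clopen set of measure greater than $0.9$ on which $\Theta(x \oplus q)$ extends $f_{s_0}(x) \res n$ and $\Psi(f_{s_0}(x) \res n)(k){\downarrow}$. The search halts, since we can first take $n$ large and then $s_0$ large. Let $m(k) = s_0$. On a subset of this clopen set of measure greater than $0.8$, we have $f_s(x) \res n = f(x) \res n$ for all $s \geq s_0$. So, for such $s$, some $j$ qualifies in the definition of $C_s(k)$. Any set of measure greater than $0.4$ meets our subset in measure greater than $0.2$. This proves the claim.

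First, assume that $p$ has the degree of a set $C$. Take $q \equiv_T C$, and choose $\Psi$ such that $\Psi(f(x)) = C$ outside a set of measure $0.01$. By \eqref{eq-modulus}, $C_s(k) = C(k)$ for $s \geq m(k)$. Thus $C$ computes a modulus for a computable approximation to itself, and so it has c.e.\ degree.

Now assume that $p$ is not total. Miller \cite{miller} showed that every Turing degree above a non-total continuous degree is a PA degree. So $f(x)$ computes a $\{0,1\}$-valued diagonally non-computable function for almost every $x$. By Lemma \ref{lem-one}, we can choose $\Psi$ to produce such a function outside a set of measure $0.01$. By \eqref{eq-modulus}, $C_s(k) \neq \{k\}(k)$ for $s \geq m(k)$.

We finish as in the proof of Arslanov's completeness criterion. The recursion theorem gives a computable function $e$ such that $\{e(j)\}(e(j)) = C_s(e(j))$ if $j$ enters $\emptyset'$ at stage $s$. In that case $s < m(e(j))$, so $\emptyset' \leq_T q$. This holds for every name $q$. Since $x' \equiv_T x \oplus \emptyset'$ for almost every $x$, we can take $B = \emptyset'$.
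\end{proof}

Theorem \ref{thm-main} puts no bound on the complexity of $f$, so we can apply it above every oracle. This lets us pass to cones, using Martin's cone theorem \cite{martin}: by Borel determinacy, a Turing invariant Borel set either contains a cone or is disjoint from one.

\begin{thm}\label{thm-cone}
Let $f$ be Borel and Turing invariant. Then one of the following holds for all $a$ in some cone.
\begin{enumerate}
\item $f(a \oplus x) \equiv_T f(a)$ for almost every $x$.
\item $f(a) \geq_T a$, and $f(a \oplus x) \equiv_T f(a) \oplus x$ for almost every $x$.
\end{enumerate}
If $f$ is countable-to-one on a cone, or above the identity on a cone, then it is the second.
\end{thm}
\begin{proof}
Both conditions define Turing invariant Borel sets of $a$. By the cone theorem, it is enough to show that for every $b$ and almost every $y$, one of them holds for $a = b \oplus y$. Apply Theorem \ref{thm-main} to the function $y \mapsto f(b \oplus y)$. If its degree is almost everywhere constant, then (1) holds for almost every $y$, by Fubini's theorem.

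Otherwise, $f(b \oplus y) \equiv_T J_p(y)$ almost everywhere for some $p$. We have $b \oplus y \equiv_T b \oplus (y \mathbin{\triangle} b)$, and the map $y \mapsto y \mathbin{\triangle} b$ preserves $\lambda$. So, for almost every $y$, the set $f(b \oplus y)$ computes both $y$ and $y \mathbin{\triangle} b$, and hence $b \oplus y$. Furthermore, for almost every $(y,x)$,
\[f((b \oplus y) \oplus x) \equiv_T J_p(y \oplus x) \equiv_T J_p(y) \oplus x \equiv_T f(b \oplus y) \oplus x.\]
Thus (2) holds for almost every $y$.

For the last statement, note that under (1) the function $x \mapsto f(a \oplus x)$ takes only countably many values on a conull set.
\end{proof}

The equation in (2) is well known for the iterates of the jump. Theorem \ref{thm-cone} shows that it holds for every Borel Turing invariant function above the identity, however non-uniform it may be. The theorem also shows that the first part of Martin's conjecture for Borel functions is equivalent to a positive answer to the following question.

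\begin{question}
Let $f$ be Borel and Turing invariant, and suppose that for all $a$ in some cone we have $f(a \oplus x) \equiv_T f(a)$ for almost every $x$. Is the degree of $f$ constant on a cone?
\end{question}

\end{document}
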